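\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Key Embedding Codes for Adversarial Qubit Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the transmission of quantum information past an adversary who may corrupt any $pn$ out of $n$ qubits. Approximate codes attaining the quantum Hamming bound $1-h(p)-p\log 3$ are known to exist, but the known codes are random and come with no efficient decoder. An explicit family with polynomial-time encoding and decoding is shown to achieve every rate below this bound, without a shared key and with any prescribed inverse-polynomial error. The adversary is computationally unbounded and may choose its qubits adaptively or query them in superposition. The construction resembles security embedding: a short secret key occupies no qubits of its own, and is both carried and concealed by the encoded payload. Rates remain positive up to $p\approx0.189$, whereas exact codes cannot pass $p=1/6$. For an adversary confined to phase errors, the same construction achieves the capacity, which is shown to be $1-h(p)$.
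\end{abstract}

\section{Introduction}

How many adversarial errors a quantum code can correct is one of the basic questions of quantum information theory. If the message must be recovered \emph{exactly}, adversarial errors are much more costly than random ones. Random errors on a fraction $p$ of the qubits can be corrected at any rate below
\begin{equation}
1-h(p)-p\log 3, \label{eq:ham}
\end{equation}
where $h$ is the binary entropy function \cite{BDSW}. This expression, known as the hashing bound or the quantum Hamming bound, is positive up to $p\approx0.189$. No exact code corrects more than about $n/6$ adversarial errors on $n$ qubits \cite{Rains}.

The picture changes if a vanishing recovery error is allowed \cite{CGS}. Leung and Smith \cite{LS08} achieved \eqref{eq:ham} against an adversary with the help of a short secret key shared in advance. Ma, Tan and Wright \cite{MTW} showed that a Haar random code achieves it with no key. Neither result provides an efficient decoder. Efficient approximate codes of nearly optimal rate are known over large alphabets \cite{BGG}, and over qubits for erasures \cite{Ber}. To our knowledge it has remained open whether \eqref{eq:ham} can be achieved \emph{efficiently} against adversarial errors on \emph{qubits}, even by a randomized construction.

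A natural approach is to scramble the codeword under a short random key, so that the errors look random, and to send the key along. The key must then reach the receiver while staying secret from the adversary. A ``naive'' scheme would protect the key and the payload with two separate codes. If the key is given $o(n)$ qubits, the adversary simply takes all of them. If it is given a constant fraction of the qubits, rate is lost. The codes of \cite{CGS,BGG} avoid this dilemma by attaching a share of the key to every symbol, which is affordable only when the symbols are large.

Ly, Liu and Blankenship \cite{LLB} met the same loss when sending a high-security and a low-security message over a classical wiretap channel. Their remedy, called \emph{security embedding}, is to encode the two messages jointly, so that what is transmitted for the low-security message also masks the high-security one. The additional protection then costs no rate. Our codes are analogous, with the key as the high-security message and the quantum payload as the low-security one. The key is never written down. It only determines how the payload is cut into short blocks and which coset code is used in each block. The encoded payload hides this choice from an adversary with limited reach, while the receiver, who holds all the qubits, can find it by trial. We call the resulting codes \emph{key embedding codes}.

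The main result of this paper is that key embedding codes achieve every rate below \eqref{eq:ham}, with a deterministic polynomial-time construction and with polynomial-size encoding and decoding circuits. The result covers the standard adversary who applies an arbitrary operation to $pn$ qubits of its choice, as well as adaptive adversaries and adversaries that query the codeword in superposition. It does not cover the still larger class of channels treated in \cite{MTW}; the difference is explained in Sec.~\ref{sec:model}.

The paper proceeds as follows. Sec.~\ref{sec:review} recalls stabilizer codes and the earlier results and techniques on which we draw. Sec.~\ref{sec:main} defines the adversarial qubit channel and proves the coding theorem. Sec.~\ref{sec:cap} compares the achieved rates with upper bounds, first for unrestricted errors and then for phase errors. Sec.~\ref{sec:con} closes with the questions that remain.

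\section{Quantum Error Correction: A Review}\label{sec:review}

Logarithms are to base two. An \emph{error} on $n$ qubits is a vector $e=(u,v)\in\F_2^{2n}$. It stands for the Hermitian operator $P_e$ whose $i$th tensor factor is $I$, $X$, $Y$ or $Z$ according as $(u_i,v_i)$ is $(0,0)$, $(1,0)$, $(1,1)$ or $(0,1)$. The \emph{weight} of $e$ is the number of factors other than $I$. We have $P_fP_e=\omega_{f,e}P_{f+e}$ with $|\omega_{f,e}|=1$, and $P_{(u,v)}$ commutes with $P_{(u',v')}$ if and only if the symplectic product $u\cdot v'+v\cdot u'$ is zero. For $a\in\{1,2,3\}$ let
\[
H_a(x):=h(x)+x\log a .
\]
For $x\le1/2$, at most $2^{nH_a(x)}$ errors have weight at most $xn$ and use only $a$ prescribed letters besides $I$.

A \emph{stabilizer code} on $b$ qubits is given by $r$ linearly independent, commuting errors $g_1,\ldots,g_r$ \cite{Got,CRSS}. We denote both the code and the span of these generators by $S$. The code space is the common $+1$ eigenspace of the $P_{g_i}$. It holds $b-r$ qubits and has a Clifford encoding circuit with $O(b^2)$ gates. The \emph{syndrome} of an error is the vector of its symplectic products with the generators. It is linear in the error and vanishes on $S$. An error with syndrome $s$ maps the code space onto the range of the projector
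\begin{equation}
\prod_{i=1}^r\frac{I+(-1)^{s_i}P_{g_i}}{2}=2^{-r}\sum_{g\in S}\pm P_g, \label{eq:proj}
\end{equation}
and different syndromes give orthogonal ranges. Stabilizer codewords are superpositions over cosets. This superposition is the quantum counterpart of the random choice within a coset in the wiretap codes of \cite{OW,LLB}. It is what will mask the key, so the payload itself need not be random.

For exact correction of $pn$ errors, the Gilbert--Varshamov argument gives the rate $1-H_3(2p)$, which vanishes at $p\approx0.095$ \cite{CRSS}. Rains \cite{Rains} proved that no exact qubit code corrects more than $\lfloor(n+1)/6\rfloor$ errors. Cr\'epeau, Gottesman and Smith \cite{CGS} found that approximate codes over exponentially large alphabets can correct almost $n/2$ errors. Bergamaschi, Golowich and Gunn \cite{BGG} approached the quantum Singleton bound efficiently over alphabets of constant size, where the constant grows as the gap to the bound shrinks. On qubits, the rate $1-H_3(p)$ was reached by the random codes of \cite{LS08,MTW} mentioned above.

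Several of our tools come from el\-se\-where. Making adversarial errors look random by a secret permutation goes back to Lipton \cite{Lip}, and Langberg \cite{Lan} showed that a key of logarithmic length suffices classically. Guruswami and Smith \cite{GS} removed the shared key for oblivious errors by hiding control information among the payload. That a classical jammer with a limited view can be made effectively blind was shown by Dey, Jaggi and Langberg \cite{DJL} and by Wang \cite{Wang}. Testing a list of candidates by gentle measurements appears in the erasure codes of Bergamaschi \cite{Ber}. Our treatment of superposition queries is a hybrid argument in the manner of \cite{BBBV}, carried out on a register that records the error, in the spirit of \cite{Zha}.

\section{Adversarial Qubit Channel}\label{sec:main}

\subsection{Channel Model}\label{sec:model}

Fix a nonempty set of letters $\cA\subseteq\{X,Y,Z\}$ and let $a=|\cA|$. An error is \emph{admissible} if all of its factors other than $I$ lie in $\cA$. The case of main interest is $a=3$, in which every error is admissible.

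The adversary owns a quantum register $A$ of arbitrary finite dimension. Every operator $U$ on the $n$ transmitted qubits and $A$ has a unique expansion
\[
U=\sum_e P_e\otimes U[e],
\]
and we say that $e$ \emph{occurs} in $U$ if $U[e]\ne0$. An \emph{access} is a unitary in which only errors of weight at most one occur. Thus an access may include any computation on $A$, and the position that it touches may be held in $A$ in superposition. A \emph{$(t,\tau)$-adversary} applies accesses $U_1,\ldots,U_\tau$ such that only admissible errors of weight at most $t$ occur in each partial product
\[
U^{(j)}:=U_j\cdots U_1 .
\]
It knows the code and has unlimited computing power. For $a=3$ the model includes the following attacks.
\begin{itemize}
\item An arbitrary channel on a set of $t$ qubits, which is the model of \cite{CGS,BGG}. The adversary swaps these qubits into $A$, operates on them, and swaps them back. This takes $2t$ accesses.
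\item The same attack with each position chosen after examining the qubits taken so far. The positions are recorded in $A$, and for each value of the record only $t$ qubits are touched.
\item Any quantum algorithm that makes $t$ accesses in superposition, since weights are subadditive under products.
\end{itemize}
By comparison, \cite{MTW} allows every channel whose Kraus operators lie in the span of the errors of weight at most $t$, whether or not it can be built up by a short sequence of accesses.

A code of rate $R$ consists of a finite set $\cK$ of keys, an isometry $V_k$ from $Rn$ qubits to $n$ qubits for each $k\in\cK$, and a decoding channel. The transmitter draws $K$ uniformly from $\cK$ and applies $V_K$ to the payload. The key is \emph{not} given to the receiver, who outputs an estimate of the key together with $Rn$ qubits.

Let $\psi$ be the initial joint state of the payload, $A$ and a reference system. Let $\rho_k$ be the final joint state of the receiver's output, $A$ and the reference when $K=k$. The code has \emph{error} $\delta$ against a given adversary if there is a channel $\cN$, acting on $A$ alone, such that for every $\psi$
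\begin{equation}
\frac1{|\cK|}\sum_{k\in\cK}\frac12\bigl\|\rho_k-\ket k\bra k\otimes\cN(\psi)\bigr\|_1\le\delta. \label{eq:err}
\end{equation}
Condition \eqref{eq:err} expresses two levels of security. The payload must arrive intact, but the adversary may know it or be entangled with it beforehand. The key must arrive intact and also be nearly independent of everything that the adversary holds. A rate is \emph{achievable} at error fraction $p$ if, for every $c\ge1$ and all large $n$, some code of at least that rate has error $n^{-c}$ against all $(pn,n^c)$-adversaries.

\subsection{Main Results}

The following theorem shows that every rate below $1-H_a(p)$ is achievable by explicit and efficient codes.

\begin{theorem}\label{thm:main}
Fix $0<p<1/2$, $0<R<1-H_a(p)$ and $c\ge1$. For all sufficiently large $n$ there is a code on $n$ qubits, of rate at least $R$ and with a key of $O(\log n)$ bits, that has error $n^{-c}$ against every $(pn,n^c)$-adversary. A deterministic algorithm outputs circuits for its encoder and decoder in time polynomial in $n$. Given the key, the encoder is a Clifford circuit with $O(n\log n)$ gates.
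\end{theorem}

Here and below, implied constants and the degrees of polynomials may depend on $p$, $R$ and $c$. The proof is given in Sec.~\ref{sec:proof}. Taking $A$ to be initially independent of the payload and the reference, and discarding $A$ and the key at the end, gives the result in its usual form.

\begin{coro}\label{cor:std}
Fix $0<p<1/2$, $0<R<1-h(p)-p\log3$ and $c\ge1$. For all sufficiently large $n$ there are explicit polynomial-time channels $\mathrm{Enc}$ and $\mathrm{Dec}$, encoding at least $Rn$ qubits into $n$ qubits, such that
\[
\tfrac12\|\mathrm{Dec}\circ\mathcal E\circ\mathrm{Enc}-\mathrm{id}\|_\diamond\le n^{-c}
\]
for every channel $\mathcal E$ that acts on at most $pn$ qubits, chosen in advance or adaptively.
\end{coro}

At $p=0.1$, where the Gilbert--Varshamov bound gives nothing, the corollary gives rate $0.37$. At $p=0.17$, where long exact codes do not exist, it gives rate $0.07$.

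\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The payload is split among blocks of $O(\log n)$ qubits, which are short enough to be decoded by table lookup. We show that any fixed error is corrected under most keys, that the adversary cannot make its error depend on the key, and that the receiver rejects every wrong key. Throughout, $n$ is sufficiently large.

Let $\gamma:=(1-H_a(p)-R)/3$, and fix $\epsilon>0$ such that $p+3\epsilon<1/2$ and
\[
H_a(p+3\epsilon)+2H_3(\epsilon)\le H_a(p)+\gamma .
\]
With $\gamma_0:=\min\{\gamma,\epsilon^2/8\}$, set
\begin{align*}
b&:=\lceil(6c+3)\gamma_0^{-1}\log n\rceil, & r&:=\lceil(H_a(p)+2\gamma)b\rceil,\\
w&:=\lfloor(p+3\epsilon)b\rfloor, & \ell&:=\lfloor\epsilon b\rfloor .
\end{align*}
Let $Q$ be the largest prime not exceeding $n/(2b)$. The code uses $n':=2bQ$ qubits, and $n'/n\to1$ by the prime number theorem. The other qubits are set to $\ket0$ and ignored by the receiver. We count them as part of $A$, so all errors below are on $n'$ qubits. Note that $pn\le(p+\epsilon)n'$.

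On $b$ qubits, let $\cB_0$ be the set of admissible errors of weight at most $w$, let $\cB_1$ be the set of all errors of weight at most $\ell$, and let $\cB:=\cB_0+\cB_1$. Our choice of parameters gives
\begin{equation}
|\cB|\,|\cB_1|\,2^{-r}\le2^{-\gamma b}. \label{eq:vol}
\end{equation}

\emph{Codebook generation.} We need three ingredients. The first is a short list of codes for the blocks, constructed in Appendix~\ref{app:inner}.

\begin{lemma}\label{lem:inner}
There is a constant $L$ and a list $\cS$ of stabilizer codes on $b$ qubits with $r$ generators each, computable in time $2^{O(b)}$, such that
\begin{enumerate}
\item[(i)] for every code in $\cS$, at most $L$ elements of $\cB$ share any one syndrome;
\item[(ii)] every nonzero error has zero syndrome for at most a fraction $6\cdot2^{-r}$ of the list.
\end{enumerate}
\end{lemma}

For a given code $S$, call $e\in\cB$ \emph{isolated} if no other element of $\cB$ has the same syndrome. Call $e\in\cB_0$ \emph{safe} if $e+f$ is isolated for every $f\in\cB_1$. By (ii), \eqref{eq:vol} and the union bound, for each fixed $e\in\cB_0$ and a uniformly chosen $S\in\cS$,
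\begin{equation}
\Pr[e\text{ is not safe for }S]\le6\cdot2^{-\gamma b}. \label{eq:safe}
\end{equation}

The second ingredient is a $16$-regular graph on $\mathbb Z_Q$ whose nontrivial eigenvalues have absolute value at most $8$. Such a graph can be constructed deterministically in polynomial time \cite{Alon}. Let $\Omega$ be the set of its walks $\omega=(\omega_1,\ldots,\omega_b)$, so that $|\Omega|=Q\cdot16^{b-1}$. By the expander Chernoff bound of \cite{Healy}, for any functions $f_1,\ldots,f_b:\mathbb Z_Q\to[0,1]$ with means $\mu_1,\ldots,\mu_b$ and a uniformly chosen $\omega\in\Omega$,
\begin{equation}
\Pr\Bigl[\sum_{i}f_i(\omega_i)\ge\sum_i\mu_i+\epsilon b\Bigr]\le2e^{-\epsilon^2b/8}. \label{eq:walk}
\end{equation}

The third ingredient keeps different keys apart. A \emph{subkey} is a pair $\kappa\in\Omega\times\cS$. A \emph{label} is a triple $(z,x,\kappa)$ with $z\in\{0,1\}$, $x\in\{0,1\}^b$ and $\kappa$ a subkey. The following lemma is proved in Appendix~\ref{app:tag}.

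\begin{lemma}\label{lem:tag}
There is a constant $D$ and a polynomial-time computable assignment of a tag $T(\lambda)\in\mathbb Z_Q^b$ to each label $\lambda$ with the following property. For all labels $\lambda\ne\lambda'$, all $\omega,\omega'\in\Omega$ and all $y,y'\in\mathbb Z_Q$, the equality
\[
y+\omega_i+T(\lambda)_i=y'+\omega'_i+T(\lambda')_i
\]
holds for at most $D$ indices $i$.
\end{lemma}

A \emph{key} is a triple $k=(x,\kappa_0,\kappa_1)$, where $x\in\{0,1\}^b$ and $\kappa_z=(\omega^z,S_z)$ are subkeys. The number of keys is $2^{O(b)}$, which is polynomial in $n$. Arrange the $n'$ qubits in $2b$ rows of length $Q$, with the rows indexed by $\{1,\ldots,b\}\times\{0,1\}$ and the columns by $\mathbb Z_Q$. For $z\in\{0,1\}$, \emph{half} $z$ of the key consists of the rows $(i,x_i\oplus z)$, $i=1,\ldots,b$. It is partitioned into $Q$ \emph{blocks} $(z,y)$, $y\in\mathbb Z_Q$. The $i$th qubit of block $(z,y)$ lies in row $(i,x_i\oplus z)$ and column
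\begin{equation}
y+\omega^z_i+T(z,x,\kappa_{1-z})_i. \label{eq:col}
\end{equation}
Each half is thus randomized by its own subkey and tagged by the \emph{other} subkey.

\emph{Encoding.} The isometry $V_k$ encodes $b-r$ payload qubits into each block, using the code $S_z$ in half $z$. In total it encodes $2Q(b-r)\ge Rn$ qubits with $O(Qb^2)=O(n\log n)$ Clifford gates.

Let $\cD_k$ be the set of errors whose restriction to every block of $k$ is isolated for the code of that block. Let $\cG_k\subseteq\cD_k$ be the set of errors whose restriction to every block is safe. Two facts follow directly from the definitions:
\begin{enumerate}
\item[(F1)] For distinct $e,e'\in\cD_k$, the isometries $P_eV_k$ and $P_{e'}V_k$ have orthogonal ranges.
\item[(F2)] If $e\in\cG_k$ and $f$ has weight at most $\ell$ in every block of $k$, then $e+f\in\cD_k$.
\end{enumerate}

\begin{lemma}\label{lem:key}
\begin{enumerate}
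\item[(i)] For every admissible $e$ of weight at most $pn$, we have $\Pr[e\notin\cG_K]\le n^{-6c-2}$.
\item[(ii)] For any keys $k\ne k'$ there is a set $\cJ$ of at least $Q$ blocks of $k'$ whose union is also a union of blocks of $k$, and each of which meets every block of $k$ in at most $D$ qubits.
\end{enumerate}
\end{lemma}

\emph{Proof:} (i) The support of $e$ has density at most $p+\epsilon$. Its density in half $z$ is the average of $b$ independent variables in $[0,1]$, the $i$th being determined by $x_i$, and has mean at most $p+\epsilon$. By Hoeffding's inequality, it exceeds $p+2\epsilon$ with probability at most $e^{-2\epsilon^2b}$.

Fix $x$ for which both halves have density at most $p+2\epsilon$. Fix also a block index $(z,y)$ and the subkey $\kappa_{1-z}$. The tag in \eqref{eq:col} is now constant. By \eqref{eq:walk}, the restriction of $e$ to this block lies in $\cB_0$ except with probability $2e^{-\epsilon^2b/8}$ over $\omega^z$. This restriction does not depend on $S_z$, so \eqref{eq:safe} applies to it. Summing over the halves and the blocks,
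\begin{align*}
\Pr[e\notin\cG_K]&\le2e^{-2\epsilon^2b}+2Q\bigl(2e^{-\epsilon^2b/8}+6\cdot2^{-\gamma b}\bigr)\\
&\le n\,2^{-\gamma_0b}\le n^{-6c-2}.
\end{align*}

(ii) By Lemma~\ref{lem:tag}, two blocks built from different labels share at most $D$ qubits. If $x\ne x'$, both labels of $k$ differ from both labels of $k'$, and we take $\cJ$ to be all the blocks of $k'$. If $x=x'$, the two keys have the same halves, and $\kappa_{1-z}\ne\kappa'_{1-z}$ for some $z$. They then use different labels in half $z$, and we take $\cJ$ to be the blocks of $k'$ in that half. \hfill$\square$

\emph{Decoding at the legitimate receiver.} For a block $B$ of a key $k$, let $\Lambda_{k,B}$ be the sum of the projectors \eqref{eq:proj} over the syndromes of the isolated errors of its code. Let $\Lambda_k:=\bigotimes_B\Lambda_{k,B}$. This is the projector onto the direct sum of the ranges of $P_eV_k$, $e\in\cD_k$.

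The receiver goes through the keys in a fixed order. For each key $k$ it performs the two-outcome measurement $\{\Lambda_k,I-\Lambda_k\}$, and it stops at the first outcome $\Lambda_k$. It then measures the syndromes, applies $P_e$ for the unique $e\in\cD_k$ with those syndromes, inverts $V_k$, and outputs $k$ and the payload. If no key is accepted, it declares failure.

To measure $\Lambda_k$, the receiver computes the syndromes into ancillas, looks them up reversibly in tables of size $2^{O(b)}$, measures the single bit that indicates acceptance, and uncomputes. The whole decoder therefore has polynomial size, and its circuit can be produced in polynomial time.

\emph{Security at the adversary.} Fix a $(pn,\tau)$-adversary with $\tau\le n^c$ and a state $\psi$. We may take $\psi$ to be pure and count the reference as a part of $A$ on which the accesses act trivially. We compare the actual attack with an ideal one that does not involve the key.

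Introduce an \emph{error register} with orthonormal basis $\{\ket e\}$. For an operator $O=\sum_fP_f\otimes O[f]$ and a vector $\phi$ of the payload and $A$, define
\[
\widetilde O(\ket e\otimes\phi):=\sum_f\omega_{f,e}\ket{f+e}\otimes O[f]\phi,
\qquad
W_k(\ket e\otimes\phi):=P_eV_k\phi .
\]
The $P_e$ form an orthonormal basis of the matrices on $n'$ qubits under the normalized trace inner product. When $\ket e$ is identified with $P_e$, the operator $\widetilde O$ is left multiplication by $O$. Hence $\widetilde O$ is unitary if $O$ is, and is a projector if $O$ is. Moreover,
\begin{equation}
W_k\widetilde O=OW_k. \label{eq:inter}
\end{equation}
We say that a vector is \emph{supported} on a set of errors if its error register lies in the span of that set. By (F1), $W_k$ preserves the norm of vectors supported on $\cD_k$. On other vectors its norm can be exponentially large.

The ideal states are the unit vectors
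\[
\Phi_0:=\ket0\otimes\psi,\qquad \Phi_j:=\widetilde U_j\Phi_{j-1}=\sum_e\ket e\otimes U^{(j)}[e]\psi .
\]
They do not depend on the key. By \eqref{eq:inter}, the actual state after $j$ accesses under key $k$ is $W_k\Phi_j$. Let $\Pi_k$ project the error register onto the span of $\cG_k$, and let $\beta_j(k):=\|(I-\Pi_k)\Phi_j\|$. Each $\Phi_j$ is supported on admissible errors of weight at most $pn$, so Lemma~\ref{lem:key}(i) gives $\mathbb E\,\beta_j(K)^2\le n^{-6c-2}$. Therefore
\begin{equation}
\mathbb E\,\beta_j(K)\le n^{-3c-1}. \label{eq:beta}
\end{equation}

Fix $k$ and let $\Delta_j:=\|W_k\Phi_j-W_k\Pi_k\Phi_j\|$. By \eqref{eq:inter},
\[
W_k\Phi_j-W_k\Pi_k\Phi_j=U_j\bigl(W_k\Phi_{j-1}-W_k\Pi_k\Phi_{j-1}\bigr)+W_k\Theta_j,
\]
where
\[
\Theta_j:=\widetilde U_j\Pi_k\Phi_{j-1}-\Pi_k\Phi_j=(I-\Pi_k)\Phi_j-\widetilde U_j(I-\Pi_k)\Phi_{j-1}.
\]
An access changes the error in at most one position. By (F2), the first expression for $\Theta_j$ shows that it is supported on $\cD_k$, so $\|W_k\Theta_j\|=\|\Theta_j\|$. The second shows that $\|\Theta_j\|\le\beta_j(k)+\beta_{j-1}(k)$. Also $\Delta_0=\beta_0(k)$, since both equal $0$ if the zero error is in $\cG_k$ and both equal $1$ otherwise. As $U_j$ is unitary, induction on $j$ yields
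\begin{equation}
\Delta_\tau+\beta_\tau(k)\le2\sum_{j=0}^\tau\beta_j(k). \label{eq:hybrid}
\end{equation}

\emph{Rejection of wrong keys.} The adversary can certainly make some blocks of a wrong key look valid. The next lemma shows that it cannot do so for all of them. Let $m:=\lfloor\ell/D\rfloor$, which tends to infinity with $n$.

\begin{lemma}\label{lem:rej}
If $k'\ne k$ and $\Phi$ is supported on $\cG_k$, then $\|\Lambda_{k'}W_k\Phi\|\le n^{-m}\|\Phi\|$.
\end{lemma}

\emph{Proof:} First consider one block $B$ of $k'$, with code $S$. On the error register of $B$, let $\Gamma_B$ be the projector onto the span of $\cB_0$. By \eqref{eq:proj} and \eqref{eq:vol},
\[
\Lambda_{k',B}=\sum_{g\in S}\alpha_gP_g,\qquad|\alpha_g|\le|\cB|2^{-r}\le2^{-\gamma b}.
\]
The entry $\bra f\widetilde\Lambda_{k',B}\ket{f'}$ therefore has modulus at most $2^{-\gamma b}$, and it vanishes unless $f+f'\in S$. In that case $f$ and $f'$ have the same syndrome. By Lemma~\ref{lem:inner}(i), the Hermitian matrix $\Gamma_B\widetilde\Lambda_{k',B}\Gamma_B$ has at most $L$ nonzero entries in each row. Bounding its norm by the largest absolute row sum gives
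\begin{equation}
\|\widetilde\Lambda_{k',B}\Gamma_B\|^2=\|\Gamma_B\widetilde\Lambda_{k',B}\Gamma_B\|\le L2^{-\gamma b}. \label{eq:one}
\end{equation}

Take $\cJ$ from Lemma~\ref{lem:key}(ii), and let $e\in\cG_k$. This error is admissible and has weight at most $w$ in every block of $k$. Its total weight on the blocks of $\cJ$ is thus at most $w|\cJ|$. It follows that $e$ has weight at most $w$ on at least $|\cJ|/(w+1)\ge m$ of them. Choose a set $J(e)\subseteq\cJ$ of $m$ such blocks. Write $\Phi=\sum_J\Phi^J$, where $\Phi^J$ collects the components with $J(e)=J$. The vectors $\Phi^J$ are orthogonal, and there are at most $(2Q)^m$ of them.

Let $\Lambda_J:=\bigotimes_{B\in J}\Lambda_{k',B}$, so that $\Lambda_{k'}=\Lambda_{k'}\Lambda_J$. The qubits on which $\Lambda_J$ acts meet each block of $k$ in at most $mD\le\ell$ positions. By (F2), $\widetilde\Lambda_J\Phi^J$ is supported on $\cD_k$. Hence
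\[
\|\Lambda_{k'}W_k\Phi^J\|\le\|\Lambda_JW_k\Phi^J\|\stackrel{(a)}=\|\widetilde\Lambda_J\Phi^J\|\stackrel{(b)}\le(L2^{-\gamma b})^{m/2}\|\Phi^J\|,
\]
where (a) uses \eqref{eq:inter} and (F1), and (b) uses \eqref{eq:one} on each of the $m$ disjoint blocks together with $\Gamma_B\Phi^J=\Phi^J$ for $B\in J$. Summing over $J$ and applying the Cauchy--Schwarz inequality,
\[
\|\Lambda_{k'}W_k\Phi\|\le(2QL2^{-\gamma b})^{m/2}\|\Phi\| .
\]
Since $2QL2^{-\gamma b}\le n^{-2}$, the lemma follows. \hfill$\square$

\emph{Analysis of the error.} Fix the true key $k$ and let $v:=W_k\Pi_k\Phi_\tau$, so that $\Lambda_kv=v$. Let $C_k$ be the ordered product of the projectors $I-\Lambda_{k'}$ over the keys tested before $k$. Telescoping the product and using Lemma~\ref{lem:rej},
\begin{equation}
\|C_kv-v\|\le\sum_{k'\ne k}\|\Lambda_{k'}v\|\le|\cK|n^{-m}. \label{eq:tele}
\end{equation}
Regard the decoder as an isometry that writes the corrected error into an error register, which is later discarded. Its branch with output $k$ is $R_k\Lambda_kC_k$, where $R_k$ is the isometry on the range of $\Lambda_k$ that sends $P_eV_k\phi$ to $\ket e\otimes\phi$ for $e\in\cD_k$. In particular, $R_kv=\Pi_k\Phi_\tau$. By \eqref{eq:hybrid} and \eqref{eq:tele},
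\begin{align*}
\|R_k\Lambda_kC_kW_k\Phi_\tau-\Phi_\tau\|
&\le\Delta_\tau+\|C_kv-v\|+\beta_\tau(k)\\
&\le2\sum_{j=0}^\tau\beta_j(k)+|\cK|n^{-m}=:\eta_k .
\end{align*}
The output of the decoding isometry thus has overlap at least $1-\eta_k$ with the unit vector $\ket k\otimes\Phi_\tau$. The trace distance between the two is at most $\sqrt{2\eta_k}$.

Discarding the error register turns $\Phi_\tau$ into $\cN(\psi)$, where
\[
\cN(\rho):=\sum_eU^{(\tau)}[e]\,\rho\,U^{(\tau)}[e]^\dagger .
\]
This map acts on $A$ alone and depends on neither $k$ nor $\psi$. It preserves the trace, as is seen by taking the normalized partial trace of $U^{(\tau)\dagger}U^{(\tau)}=I$ over the $n'$ qubits. The unused qubits that we counted as part of $A$ are prepared before $\cN$ and discarded after it.

Finally, $|\cK|$ is polynomial in $n$ while $m\to\infty$, so \eqref{eq:beta} gives
\[
\mathbb E\,\eta_K\le2(n^c+1)n^{-3c-1}+|\cK|n^{-m}\le\tfrac12n^{-2c}.
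\]
By concavity of the square root, the left side of \eqref{eq:err} is at most $\sqrt{2\,\mathbb E\,\eta_K}\le n^{-c}$. This proves Theorem~\ref{thm:main}.

\section{Capacity of Adversarial Qubit Channels}\label{sec:cap}

\subsection{Unrestricted Errors}

Let $C_3(p)$ be the supremum of the achievable rates when $\cA=\{X,Y,Z\}$. Let $Q_{\rm dep}(p)$ be the quantum capacity of the depolarizing channel, which applies each of $X$, $Y$ and $Z$ with probability $p/3$. The next theorem shows how little room is left above Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:dep}
For $0<p<1/2$,
\[
1-h(p)-p\log3\le C_3(p)\le Q_{\rm dep}(p).
\]
In particular, $C_3(p)=1-h(p)-p\log3+O(p^2\log(1/p))$ as $p\to0$.
\end{theorem}

\emph{Proof:} The lower bound is Theorem~\ref{thm:main}. For the upper bound, fix $p'<p$. With probability tending to one, $n$ uses of the depolarizing channel with parameter $p'$ apply an error of weight at most $pn$. Each such error can be applied by a $(pn,n)$-adversary. Any achievable rate is therefore also achievable over this channel, and $C_3(p)\le Q_{\rm dep}(p')$. Let $p'\to p$ and use the continuity of the quantum capacity \cite{LS09}. The last statement follows from the estimate $Q_{\rm dep}(p)\le1-H_3(p)+O(p^2\log(1/p))$ of \cite{LLS}. \hfill$\square$

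Consequently, any improvement on the rate of Theorem~\ref{thm:main} would also beat the hashing bound for random errors. Small improvements of that kind are known at high noise \cite{DSS}, and we do not know whether they survive against an adversary.

\subsection{Phase Errors}

Now let $\cA=\{Z\}$, and let $C_1(p)$ be the supremum of the achievable rates. The adversary may measure qubits in the computational basis, query them in superposition, and apply phases that depend on what it has learned. A code built from a classical code of distance greater than $2pn$ has vanishing rate once $p\ge1/4$, by the Plotkin bound. Key embedding codes, in contrast, achieve the capacity for every $p$.

\begin{theorem}\label{thm:deph}
For $0<p<1/2$ we have $C_1(p)=1-h(p)$, and every smaller rate is achieved by explicit codes with polynomial-time encoding and decoding.
\end{theorem}

\emph{Proof:} Achievability is Theorem~\ref{thm:main} with $a=1$. For the converse, argue as in Theorem~\ref{thm:dep} with the dephasing channel that applies $Z$ with probability $p'<p$. Its quantum capacity is $1-h(p')$ \cite{DS}. Letting $p'\to p$ completes the proof. \hfill$\square$

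\section{Concluding Remarks}\label{sec:con}

We have shown that the quantum Hamming bound can be attained on qubits by explicit, efficiently decodable approximate codes, with no key shared in advance. The scrambling key is treated as a high-security message and embedded in the payload at no cost in rate. A single property of the blocks serves two purposes: an operation that touches each block lightly cannot tell how the qubits were grouped. This keeps the key from the adversary, and it lets the receiver try wrong keys without damaging the payload.

Two limitations remain. First, the error is inverse-polynomial, whereas the codes of \cite{BGG,MTW} have exponentially small error. Our receiver tries every key, and an adversary can guess the key with probability $1/|\cK|$, so a negligible error in polynomial time will need a different way of finding the key. Second, the bound \eqref{eq:hybrid} relies on the attack being a sequence of accesses. We have not obtained an efficient decoder at these rates for every channel whose Kraus operators lie in the span of the low-weight errors.

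\appendix

\section{Proof of Lemma~\ref{lem:inner}}\label{app:inner}

Let $F$ be a binary $r\times b$ matrix and $M$ a symmetric binary $b\times b$ matrix. To each row $\xi$ of $F$ associate the generator $(\xi,\xi M)$. These generators commute because $M$ is symmetric, and they are independent if $F$ has rank $r$. The syndrome of $e=(u,v)$ is $F(v+Mu)$.

Let $\nu:=\lceil2/\gamma\rceil$, and let $e_1,\ldots,e_j$ be linearly independent errors with $j\le\nu$. First suppose that $F$ and $M$ are independent and uniform. Let $d(M)$ be the dimension of the space of pairs $(u,v)$ in the span of $e_1,\ldots,e_j$ that satisfy $v=Mu$. Given $M$, all $j$ syndromes vanish with probability $2^{-r(j-d(M))}$.

The span has at most $2^{jd}$ subspaces of dimension $d$. For $v=Mu$ to hold throughout one of them, the $u$-parts of a basis must be independent. After a change of basis, the condition then prescribes $d$ columns of a uniform symmetric matrix, which contain $bd-d(d-1)/2$ free entries. Hence $\Pr[d(M)=d]\le2^{(2\nu-b)d}$. Since $b-r\to\infty$, the probability that all $j$ syndromes vanish is at most
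\[
2^{-rj}\sum_{d=0}^j2^{(2\nu-(b-r))d}\le2\cdot2^{-rj}.
\]

A multiset in $\F_2^N$ is $\zeta$-\emph{biased} if every nontrivial character has mean at most $\zeta$ in absolute value on it. Such multisets of size $O((N/\zeta)^2)$ can be constructed in time polynomial in their size \cite{AGHP}. The Fourier coefficients of the indicator of an affine subspace have absolute values summing to one, so its probability under such a multiset is within $\zeta$ of its density.

Now draw the free entries of $F$ and of $M$ from two independent $\zeta$-biased multisets with $\zeta:=2^{-\nu b-1}$. There are $2^{O(b)}$ outcomes. The vanishing of the syndromes is an affine condition on $M$ for fixed $F$, and a linear condition on $F$ for fixed $M$. Replacing one distribution at a time, we obtain
\begin{equation}
\Pr[e_1,\ldots,e_j\text{ all have zero syndrome}]\le2\cdot2^{-rj}+2\zeta\le3\cdot2^{-rj}. \label{eq:univ}
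\end{equation}
Similarly, a union bound over the nonzero combinations of rows shows that $F$ has rank less than $r$ with probability at most $2^r(2^{-b}+\zeta)\le1/4$.

For property (i) we use the argument of Zyablov and Pinsker \cite{ZP}. Let $L:=2^\nu$. If more than $L$ elements of $\cB$ share a syndrome, they include $e_0,e_1,\ldots,e_\nu$ such that the differences $e_i+e_0$, $i=1,\ldots,\nu$, are linearly independent. These differences have zero syndrome. By \eqref{eq:univ} and \eqref{eq:vol}, this happens with probability at most
\[
3|\cB|^{\nu+1}2^{-r\nu}\le3\cdot2^b\cdot2^{-\gamma\nu b}\le3\cdot2^{-b}\le1/4 .
\]

Let $\cS$ be the list of outcomes for which $F$ has rank $r$ and (i) holds. Both conditions can be checked in time $2^{O(b)}$. At least half of the outcomes are kept, so \eqref{eq:univ} with $j=1$ gives (ii). Repeated codes are treated as distinct entries of the list. \hfill$\square$

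\section{Proof of Lemma~\ref{lem:tag}}\label{app:tag}

Since $b=O(\log n)$, there is a constant $C$ such that the number of labels times $|\Omega|^2Q$ is at most $n^C$. Let $D:=\lceil2C\rceil$. The candidate tags are the vectors $(f(1),\ldots,f(b))$, where $f$ is a polynomial of degree at most $D$ over $\mathbb Z_Q$. Any $D+1$ coordinates of a uniformly chosen candidate are independent and uniform.

Assign tags to the labels one at a time. A candidate for the next label is unsuitable only if it takes prescribed values on some $D+1$ coordinates. The prescribed values are determined by an earlier label, two walks, and the difference $y-y'$. As $Q\ge b\sqrt n$, the fraction of unsuitable candidates is at most
\[
n^C\binom b{D+1}Q^{-(D+1)}\le n^{C-(D+1)/2}<1 .
\]
A suitable candidate therefore exists at every step. The numbers of labels, candidates and conditions are all polynomial in $n$, so exhaustive search finds the tags in polynomial time. \hfill$\square$

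\end{document}
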